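\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\lk}{\mathrm{lk}}

\begin{document}

\title{On the minimality of tight triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"uhnel and Lutz conjectured that a tight triangulation of a closed manifold has the fewest possible vertices. This holds in dimension at most $3$, and Datta and Murai proved it for $d$-manifolds with no homology in degrees $1<i<d-1$. We show that (a) the conjecture is false in every dimension $d\geq4$, and fails by a constant factor; (b) for $d\geq3$ and all large $b$, the Novik--Swartz bound is the exact minimum number of vertices of a connected sum of $b$ copies of $S^{d-1}\times S^1$. In particular, every dimension $d\geq3$ contains infinitely many tight triangulations.
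\end{abstract}

\maketitle

\noindent{\small{\em MSC 2020\,:} 57Q15, 05E45, 05C70.

\noindent{\em Keywords:} Tight triangulations; Minimal triangulations; Stacked manifolds; Graph decompositions.}

\section{Introduction}

Tightness is a combinatorial substitute for convexity, and it has long been expected to single out the smallest triangulations of a manifold. In this paper, we determine the dimensions in which this expectation is correct.

For a simplicial complex $\Delta$ and a set $W$ of vertices, let $\Delta[W]$ be the subcomplex induced on $W$. A connected complex $\Delta$ is {\em tight} over a field $\FF$ if $H_i(\Delta[W];\FF)\to H_i(\Delta;\FF)$ is injective for all $i$ and $W$. A tight complex is {\em neighborly}, that is, its graph is complete. K\"uhnel and Lutz \cite[Conjecture 1.3]{KL} conjectured that a tight triangulation of a closed manifold minimizes the number of faces of each dimension, and in particular the number of vertices.

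Datta and Murai \cite{DM} proved that a tight $d$-manifold with $d\geq4$ and $\beta_i=0$ for $1<i<d-1$ is stacked, and deduced that it is vertex minimal. Bagchi, Datta and Spreer \cite{BDS} proved the conjecture in dimension at most $3$, and Murai \cite{Mu} treated the products $S^i\times S^j$ with $j>2i$. As far as we know, the conjecture has remained open in each dimension $d\geq4$.

We disprove it in all these dimensions. For every $d\geq4$, there are $\eta>0$ and infinitely many $n$ for which some $n$-vertex combinatorial $d$-manifold is tight over every field and is PL homeomorphic to one with at most $(1-\eta)n$ vertices (Theorem \ref{thm:main}). These manifolds have $\beta_i=0$ for $2<i<d-2$, so the vanishing range in the theorem of Datta and Murai cannot be shortened by one at each end. In dimension $4$, one manifold can even have tight triangulations with arbitrarily many different numbers of vertices (Corollary \ref{cor:four}).

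Our second result concerns the manifolds covered by their theorem. Datta and Singh \cite{DS} and Burton, Datta, Singh and Spreer \cite{BDSS2} constructed tight triangulations of connected sums of sphere bundles over the circle. However, it was not known whether any fixed dimension $d\geq3$ contains infinitely many tight triangulations \cite{BDSS2}, or whether any connected sum of copies of $S^2\times S^1$ has one \cite{BDS}. For $d\geq3$ and all large $b$, we find the minimum number of vertices of $(S^{d-1}\times S^1)^{\#b}$ and decide when this manifold has a tight triangulation (Corollary \ref{cor:heawood}). This is a higher-dimensional analogue, for large genus, of the Ringel--Youngs theorem \cite{Ri}, and it answers both questions.

Both results come from an existence theorem (Theorem \ref{thm:exist}): a connected sum of given triangulated manifolds can be made neighborly by adding many $1$-handles, subject only to the count of edges. The outcome is tight if the summands satisfy a weaker condition, which we call semi-tightness. This condition does not force a summand to use few edges. Replacing wasteful semi-tight summands by economical ones then saves vertices.

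This paper is organized as follows. Section 2 contains definitions and known results. Section 3 describes a way of gluing manifolds which share vertices. In Section 4, we prove the existence theorem. In Section 5, we construct semi-tight sphere bundles over $S^2$ in every dimension $d\geq5$. In Section 6, we obtain the counterexamples.

\section{Preliminaries}

Throughout, $d\geq3$ and $\kappa=\binom{d+2}2$. Unless a boundary is mentioned, a {\em manifold} is a closed, connected, oriented combinatorial $d$-manifold. We write $\cong$ for PL homeomorphism and put $M_b=(S^{d-1}\times S^1)^{\#b}$. Homology is taken over an arbitrary field, and no construction depends on the field. The numbers of vertices and edges are $f_0$ and $f_1$, and
\begin{equation}\label{eq:g2}
g_2(\Delta):=f_1-(d+1)f_0+\kappa=\binom{f_0-d-1}2-\#\{\text{non-edges of }\Delta\}.
\end{equation}
Connected sums are formed along facets and respect orientations. The number $g_2$ is additive under them. A {\em stacked sphere} is a connected sum of boundaries of simplices; it has $g_2=0$.

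A {\em matching} of a manifold assigns to each vertex $u$ a facet $\sigma_u\ni u$, with distinct vertices receiving distinct facets. One exists by Hall's theorem, since each facet has $d+1$ vertices and each vertex lies in at least $d+1$ facets.

\begin{definition}
A manifold $\Delta$ is {\em semi-tight} if $H_i(\Delta[W])\to H_i(\Delta)$ is injective for all $W$ and all $1\leq i\leq d-2$.
\end{definition}

For a linear order $<$ on the vertex set $V$, let $V_{<v}=\{u:u<v\}$ and
\[
\mu_i(\Delta,<)=\sum_{v\in V}\dim\widetilde H_{i-1}\big(\lk_\Delta(v)[V_{<v}]\big).
\]
The next lemma is a variant of the Morse-theoretic criterion for tightness used by Bagchi and Datta \cite{BD}.

\begin{lemma}\label{lem:morse}
Let $\Delta$ be a manifold of dimension $d\geq4$.
\begin{enumerate}[{\rm(i)}]
\item $\Delta$ is semi-tight if and only if $\mu_i(\Delta,<)=\beta_i(\Delta)$ for all orders $<$ and all $2\leq i\leq d-2$.
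\item In the definition of semi-tightness it suffices to consider $1\leq i\leq d-3$.
\item If $\Delta$ is semi-tight and neighborly, then it is tight.
\item Connected sums of semi-tight manifolds are semi-tight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_i(<)$ be the sum over $v$ of the dimensions of the kernels of $H_i(\Delta[V_{<v}])\to H_i(\Delta[V_{<v}\cup\{v\}])$. Injectivity in degree $i$ for all $W$ is equivalent to $k_i(<)=0$ for all orders. The exact sequences of these pairs give $\mu_i=\beta_i+k_i+k_{i-1}$, which proves (i). Alexander duality in the vertex links gives $\mu_i(\Delta,<)=\mu_{d-i}(\Delta,>)$. By Poincar\'e duality and induction on $i$, we get $k_i(<)=k_{d-1-i}(>)$. This proves (ii). It also proves (iii), since $k_0=0$ for a neighborly complex.

For $(d-1)$-spheres $L_1,L_2$ and $1\leq j\leq d-3$, the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:sum}
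\widetilde H_j((L_1\#L_2)[W])\cong\widetilde H_j(L_1[W])\oplus\widetilde H_j(L_2[W]),
\end{equation}
because deleting a $(d-1)$-face does not affect these degrees. So $\mu_i$ is additive for $2\leq i\leq d-2$, and (iv) follows from (i).
\end{proof}

We shall use two known results. In the first, the inequality is due to Novik and Swartz \cite{NS}. The equality case is due to Effenberger \cite{Ef} and Datta and Murai \cite{DM} for $d\geq4$; see \cite{BDSS1,BDS} for $d=3$.

\begin{proposition}\label{prop:known}
An $n$-vertex triangulation of $M_b$ satisfies $\binom{n-d-1}2\geq\kappa b$, with equality if and only if it is tight.
\end{proposition}

The second is a case of \cite[Corollary 1.4]{Mo}, which rests on \cite{GKLMO}.

\begin{proposition}[Glock--K\"uhn--Lo--Montgomery--Osthus, Montgomery]\label{prop:decomp}
Let $H$ be a graph with chromatic number $\chi\geq4$ whose degrees have greatest common divisor $1$. Let $n$ be sufficiently large in terms of $H$, and let $G$ be an $n$-vertex graph with minimum degree at least $(1-\frac1{200\chi})n$. If $f_1(H)$ divides $f_1(G)$, then the edges of $G$ can be partitioned into copies of $H$.
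\end{proposition}

\section{Gluing along tubes}

In this section, we put Walkup's handle addition \cite{Wk} into a form which creates no new vertices.

Let $\sigma,\tau$ be sets of size $d+1$ with $|\sigma\cap\tau|\leq1$. Choose orderings $a_1,\dots,a_r$ of $\sigma\setminus\tau$ and $b_1,\dots,b_r$ of $\tau\setminus\sigma$. The simplices
\[
(\sigma\cap\tau)\cup\{b_1,\dots,b_i,a_i,\dots,a_r\},\qquad1\leq i\leq r,
\]
form a $(d+1)$-ball $T$, which we call a {\em tube} with {\em ends} $\sigma$ and $\tau$. Its boundary is a stacked sphere containing both ends. The edges $a_ib_j$ with $j\leq i$ are its {\em rungs}. Every face of $T$ which lies in neither end contains a rung. If $\sigma\cap\tau=\{v\}$, we call $v$ the {\em apex}, and there are $\kappa-d-1$ rungs. If $\sigma\cap\tau=\emptyset$, we call $T$ a {\em bridge}, and there are $\kappa$ rungs.

Suppose the ends are oriented. The tube is {\em coherent} if some orientation of $\partial T$ is opposite to the given one on both ends. Exchanging $a_1$ and $a_2$ turns an incoherent tube into a coherent one.

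\begin{definition}
A {\em system} on a finite set $V$ consists of manifolds with vertices in $V$, called {\em blocks}, and coherent tubes whose ends are facets of blocks, such that
\begin{enumerate}[{\rm(a)}]
\item no facet is an end of two tubes;
\item the edges of the blocks and the rungs of the tubes are all distinct;
\item for each $v\in V$, the blocks containing $v$, joined by the tubes with apex $v$, form a tree.
\end{enumerate}
The {\em complex} of the system is the union of the blocks and the boundaries of the tubes, with all ends deleted.
\end{definition}

\begin{lemma}\label{lem:glue}
Suppose that a system with blocks $Q_1,\dots,Q_k$ and $t$ tubes has a connected complex $\Delta$. Put $b=t-k+1$. Then $\Delta$ is a manifold, and
\[
\Delta\cong Q_1\#\cdots\#Q_k\#M_b,\qquad g_2(\Delta)=\sum g_2(Q_j)+\kappa b.
\]
If $d\geq4$ and all blocks are semi-tight, then $\Delta$ is semi-tight.
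\end{lemma}

\begin{proof}
Fix $v\in V$. By (b), the links of $v$ in different blocks are disjoint. The link of $v$ in the boundary of a tube is a stacked sphere. It is glued to the link in one block, or to the links in two blocks if $v$ is the apex, and its remaining vertices are joined to $v$ by rungs. By (a)--(c), $\lk_\Delta(v)$ is therefore a connected sum of the spheres $\lk_{Q_j}(v)$ with $v\in Q_j$ and of stacked spheres. So $\Delta$ is a combinatorial manifold.

Take disjoint copies of the blocks, and form the connected sum of each sphere $\partial T$ with a block along its first end $\sigma$. Then, one tube at a time, delete the two copies of the second end $\tau$ and identify their boundaries. These copies are disjoint: the vertices of $\tau\setminus\sigma$ in $\partial T$ have not yet been identified with anything, and the two copies of the apex are still distinct by (c). Each step is thus a connected sum or the addition of a $1$-handle, and it respects orientations. By (b) and (c), the final space is $\Delta$. This gives its PL type.

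By (c), exactly $t_1=\sum f_0(Q_j)-|V|$ tubes have an apex. Hence $f_1(\Delta)=\sum f_1(Q_j)+\kappa t-(d+1)t_1$, which is the formula for $g_2$. Finally, \eqref{eq:sum} and the description of the links give $\mu_i(\Delta,<)=\sum_j\mu_i(Q_j,<)$ for $2\leq i\leq d-2$. The Betti numbers are additive in the same range, so Lemma \ref{lem:morse}(i) applies.
\end{proof}

\section{Existence of neighborly triangulations}

In this section, we prove the following.

\begin{theorem}\label{thm:exist}
Let $d\geq3$ and let $\mathcal P$ be a finite set of $d$-manifolds. There is $c>0$ such that the following holds for all large $n$. Let $P_1,\dots,P_a\in\mathcal P$, with repetitions allowed and $0\leq a\leq cn^2$. Let $b$ be an integer with
\[
0\leq\binom{n-d-1}2-\sum g_2(P_i)-\kappa b\leq cn^2.
\]
Then there is an $n$-vertex manifold $\Delta\cong P_1\#\cdots\#P_a\#M_b$ with $g_2(\Delta)=\sum g_2(P_i)+\kappa b$. If $d\geq4$ and all $P_i$ are semi-tight, then so is $\Delta$.
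\end{theorem}

We use the absorbing method for graph decompositions, as in \cite{BKLO}; see \cite{GPRS} for another application to simplicial complexes. A decomposition alone is not enough, since the blocks at each vertex must be joined into a tree, and the tubes which join them use edges too. We begin with a sparse system to which blocks can be attached. Like the examples in \cite{DS,BDSS2}, it has cyclic symmetry.

\begin{lemma}\label{lem:base}
There is $C=C(d)$ such that, for $0<\gamma<1/C$ and all large $n$, there is a translation invariant system on $\ZZ/n\ZZ$ whose blocks are stacked spheres and which has the following properties.
\begin{enumerate}[{\rm(i)}]
\item Its graph $G_0$ has degree at most $C\gamma n$ and chromatic number at most $C$. Any two vertices have at most $C\gamma^2n$ common neighbors.
\item There are disjoint families $F_v=F_0+v$, each consisting of $\lfloor\gamma n\rfloor$ facets of blocks which are not ends of tubes. Any two members of $F_v$ meet exactly in $v$.
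\end{enumerate}
\end{lemma}

We call the members of $F_v$ the {\em ports} at $v$.

\begin{proof}
Start with the boundary of a $(d+1)$-simplex and a matching. If we subdivide a facet assigned to $u$ by a new vertex $w$, we can assign two of the $d+1$ new facets to $u$ and two others to $w$. Repeating this, we obtain a stacked sphere $B$ in which each vertex has two facets of its own, and one vertex $u^*$ has a third facet $\sigma^*$. Let $k=f_0(B)$.

Take $m=\lfloor\gamma n\rfloor$ disjoint copies $B_i$ of $B$, and let $U$ be the set of all their vertices. An Euler circuit in a connected $2k$-regular simple graph on $m$ nodes visits each node $k$ times. So we can list $U$ in such a way that consecutive terms lie in different copies, and no two copies are consecutive twice. For consecutive terms $u,u'$, let $\sigma$ be the second facet of $u$ and $\sigma'$ the first facet of $u'$. Order $\sigma\setminus\{u\}$ and $\sigma'\setminus\{u'\}$ so that they define a coherent tube when $u$ and $u'$ are identified.

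Given $x:U\to\ZZ/n\ZZ$, take as blocks all translates of all $x(B_i)$. For each consecutive pair $u,u'$ and each $v$, take the tube with ends $x(\sigma)-x(u)+v$ and $x(\sigma')-x(u')+v$. Let $\mathcal L$ consist of the following linear forms and their negatives: the forms $x(a)-x(b)$ for distinct $a,b$ in one copy, and the forms
\[
x(a)-x(u)-x(b)+x(u'),\qquad a\in\sigma\setminus\{u\},\ b\in\sigma'\setminus\{u'\},
\]
for consecutive $u,u'$. These forms are distinct, and each variable occurs in $O(1)$ of them. (In this proof, implied constants depend only on $d$.) Suppose that they take distinct values at $x$. Then we have a system, in which the blocks at $v$ correspond to the elements of $U$ and form a path. Its degree is at most $|\mathcal L|=O(\gamma n)$, and the facets $x(\sigma_i^*)-x(u_i^*)+v$ satisfy (ii).

We choose the values of the variables in turn. A form is {\em completed} when its last variable is chosen. Each step completes $O(1)$ members of $\mathcal L$ and $O(\gamma n)$ differences $\ell-\ell'$ of distinct members. The coefficients of these differences lie in $\{0,\pm1,\pm2\}$. Forbid the values for which a completed difference vanishes, and those for which a completed member of $\mathcal L$ is within $n/C'$ of $0$. For a large constant $C'$ and small $\gamma$, at least $n/2$ values remain, and we choose one uniformly at random. The forms then take distinct values. Intervals of length $n/C'$ are independent sets in $G_0$, which bounds the chromatic number.

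Fix $y\neq0$. The number of common neighbors of $v$ and $v+y$ is at most the number of pairs with $\ell-\ell'=y$. Given the earlier choices, a step completes such a pair with probability $O(\gamma)$. It completes at most $O(1)$ of them, since one of $\ell,\ell'$ contains the current variable and determines the other. There are $km$ steps. By Chernoff's inequality, the number of pairs is $O(\gamma^2n)$ with probability $1-e^{-\Omega(n)}$. So some outcome works for all $y$.
\end{proof}

\begin{lemma}\label{lem:dense}
For every $h$, there is a manifold $H\cong M_b$, for some $b$, with $g_2(H)=\kappa b$ and with the following properties. Its degrees are at least $h$ and have greatest common divisor $1$. Its chromatic number lies between $4$ and $C+d+1$. It has a matching in which each vertex lies in exactly $d+1$ of the assigned facets. It is semi-tight if $d\geq4$.
\end{lemma}

\begin{proof}
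Apply Lemma \ref{lem:base} with $\gamma<1/(2C(d+1)^2)$ and $n$ a large prime. The graph is connected and regular of degree at least $\lfloor\gamma n\rfloor$. Take three ports at $0$. The translates of the first form the matching. By the degree bound, some translate of the third is disjoint from the second and is joined to it by no edge. Add a coherent bridge between these two facets. The degree of its vertex $a_1$ rises by one, most degrees are unchanged, and the chromatic number rises by at most $d+1$. Now apply Lemma \ref{lem:glue}.
\end{proof}

The next lemma provides a configuration which can either cover or leave uncovered $\kappa$ prescribed pairs.

\begin{lemma}\label{lem:absorber}
Let $X$ be a set of $\kappa$ pairs of vertices. On the vertices of $X$ and a bounded number of new vertices, there are two families of edge-disjoint oriented stacked spheres, called {\em off} and {\em on}, with the following properties.
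\begin{enumerate}[{\rm(i)}]
\item The families are in bijection. Corresponding spheres have the same vertices and a common matching, on whose facets their orientations agree.
\item The on family has a coherent bridge whose ends are not in the matchings.
\item Every edge of the off family contains a new vertex. The edges of the on family and the rungs of the bridge are, without repetition, the edges of the off family and the members of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=\{a,b\}$ and $e'=\{a',b'\}$ be disjoint pairs in a set $U$ of size $d+3$. The stacked sphere $\partial e*\partial(U\setminus e)$ contains all pairs in $U$ except $e$, and similarly for $e'$. Orient the first as the boundary of the sum of the facets $U\setminus\{a\}$ and $U\setminus\{b\}$ of the oriented sphere $\partial U$, and the second in the same way but with the opposite sign. The facets $U\setminus\{a,a'\}$ and $U\setminus\{b,b'\}$ cover $U$ and lie in both spheres with the same orientation. Subdivide these two facets, and then each of the resulting facets. Every vertex now lies in at least $d+1$ of the new facets, so Hall's theorem gives a common matching. We call this pair of spheres a {\em switch} for $e,e'$. In one state it contains $e$ but not $e'$, in the other $e'$ but not $e$, and its other edges are the same in both states.

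Let $X=\{x_1,\dots,x_\kappa\}$. On new vertices, take two copies of the sphere $B$ from the proof of Lemma \ref{lem:base}. Take a coherent bridge between their facets $\sigma^*$, with rungs $z_1,\dots,z_\kappa$. For each $j$, take a pair $y_j$ of further new vertices, a switch for $z_j,y_j$ and a switch for $y_j,x_j$. All other vertices of the switches are new and distinct. Both families contain the two copies of $B$. In the off family, the two switches contain $z_j$ and $y_j$ respectively. In the on family, they contain $y_j$ and $x_j$.
\end{proof}

Fix $s\geq2d+2$ which bounds the number of vertices in Lemma \ref{lem:absorber} and in each member of $\mathcal P$. Let $\Gamma$ be a graph on $V=\ZZ/n\ZZ$, and let $E_v\subseteq F_v$ for each $v$. We call $\Gamma$ {\em $\rho$-rich} for the $E_v$ if, for each $v$ and each $S\subseteq V\setminus\{v\}$ with $|S|\leq s$, there are at least $\rho n$ ports $\tau\in E_v$ such that $\tau\setminus\{v\}$ is completely joined to $S$ in $\Gamma$. We consider two kinds of {\em tasks}.

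A {\em placement} is given by a set $S$ of {\em roots} and a number $t\leq s-|S|$. It asks for $t$ further vertices, adjacent in $\Gamma$ to each other and to $S$, and it claims these edges. A {\em connection} is given by a set $\sigma$ of $d+1$ roots and a vertex $v\in\sigma$. It asks for $\tau\in E_v$ with $\tau\setminus\{v\}$ completely joined to $\sigma\setminus\{v\}$ in $\Gamma$, and it claims these edges and the port $\tau$.

\begin{lemma}\label{lem:greedy}
Let $\delta>0$ be small in terms of $\rho$ and $s$, let $n$ be large, and let $\Gamma$ be $\rho$-rich. Suppose that at most $\delta n^2$ tasks are given, and each vertex is a root of at most $\delta n$ of them. Then the tasks can be carried out with disjoint claims, so that each vertex takes part in at most $3\sqrt\delta\,n$ of them. After the claimed edges and ports are removed, $\Gamma$ is $\rho/2$-rich.
\end{lemma}

\begin{proof}
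Treat the tasks in turn, and never choose a vertex which has already been chosen $\sqrt\delta\,n$ times. At most $s\sqrt\delta\,n$ vertices are excluded in this way. Each vertex takes part in at most $3\sqrt\delta\,n$ tasks, and so lies in at most $3s\sqrt\delta\,n$ claimed edges. Given $v$ and $S$, discard a port at $v$ if it is claimed, or if one of its other vertices is excluded or is joined to $S$ by a claimed edge. The ports at $v$ are disjoint outside $v$, so at most $(\delta+s\sqrt\delta+3s^2\sqrt\delta)n\leq\rho n/2$ are discarded. A remaining port solves a connection. It also supplies the next vertex of a placement, if $S$ is the set of vertices found so far and $v$ is any other vertex.
\end{proof}

To {\em attach} a new block with a matching $(\sigma_u)$, we carry out the connection $(\sigma_u,u)$ for each of its vertices $u$, and join $\sigma_u$ to the chosen port by a coherent tube with apex $u$. The block becomes a leaf of the tree at each of its vertices.

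\begin{proof}[Proof of Theorem $\ref{thm:exist}$]
We choose $\gamma$ small, then $\varepsilon$ small, then $h$ large and finally $n$ large, each in terms of $d$, $\mathcal P$ and the earlier choices. Put $c=\varepsilon/2$. Implied constants depend only on $d$ and $\mathcal P$. Start with the system of Lemma \ref{lem:base}, and split each $F_v$ into two halves $F_v'$ and $F_v''$.

\smallskip
{\em Step 1: reserving edges.} Put each non-edge of $G_0$ independently into $R_1$, $R_2$ or $\Gamma$, with probabilities $\varepsilon$, $2\varepsilon$ and $1-3\varepsilon$. Fix $v$ and $S\not\ni v$ with $|S|\leq s$. By Lemma \ref{lem:base}, at most $s(1+C\gamma^2n)\leq\gamma n/8$ ports at $v$ have a vertex other than $v$ which lies in $S$ or is adjacent to $S$ in $G_0$. For the other ports, the sets of pairs leading to $S$ are disjoint. By Chernoff's inequality and a union bound, we may therefore assume the following. The graph $\Gamma$ is $\gamma/4$-rich for the $F_v'$. The graph $R_1$ is $\rho$-rich for the $F_v''$, where $\rho=\gamma\varepsilon^{ds}/4$. The graph $R=R_1\cup R_2$ has maximum degree at most $4\varepsilon n$, and $|R_2|\geq\max(|R_1|,cn^2)$.

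List the edges of $R$ so that no two consecutive ones are in $R_1$. Let $\mathcal X$ be the family of $\kappa$-subsets of $R$ which lie within $2\kappa$ consecutive terms. Each edge is in $O(1)$ members of $\mathcal X$. If $R_2\subseteq R'\subseteq R$, then cutting the list of $R'$ into runs of length $\kappa$ gives $\lfloor|R'|/\kappa\rfloor$ disjoint members of $\mathcal X$.

\smallskip
{\em Step 2: adding the summands.} Use Lemma \ref{lem:greedy} in $\Gamma$, with $\delta=O(\varepsilon)$, to place copies of $P_1,\dots,P_a$ and the off family of Lemma \ref{lem:absorber} for every $X\in\mathcal X$. The roots of the latter placement are the vertices of $X$. Use the lemma again, with $\delta=O(\varepsilon^{1/2})$, to attach all these blocks. The resulting system has no edge in $R$ and has maximum degree at most $(C\gamma+O(\varepsilon^{1/4}))n$.

\smallskip
{\em Step 3: covering the edges outside $R$.} Let $G$ consist of the pairs which are neither in $R$ nor edges of the system. Let $H$ be given by Lemma \ref{lem:dense}. Its chromatic number is bounded in terms of $d$ alone, so $G$ satisfies the degree condition of Proposition \ref{prop:decomp} with room to spare. Hence all but fewer than $f_1(H)$ edges of $G$ can be partitioned into copies of the graph of $H$. We regard these as blocks isomorphic to $H$. Extend each leftover edge to the boundary of a $(d+1)$-simplex by a placement in $R_1$.

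Each vertex lies in at most $n/h$ copies of $H$. So it is a root of at most $(d+2)n/h$ of the connections needed to attach all the new blocks. Since $h$ is large in terms of $\rho$, Lemma \ref{lem:greedy} lets us attach them, using $R_1$ and the ports in the $F_v''$.

\smallskip
{\em Step 4: covering the reserved edges.} The set $R'$ of non-edges of the system now satisfies $R_2\subseteq R'\subseteq R$. In particular, its complex is connected. By Lemma \ref{lem:glue} and \eqref{eq:g2}, the complex triangulates $P_1\#\cdots\#P_a\#M_{b_0}$, where
\[
\sum g_2(P_i)+\kappa b_0=\binom{n-d-1}2-|R'|.
\]
Since $|R'|\geq cn^2$, the hypothesis on $b$ gives $0\leq\kappa(b-b_0)\leq|R'|$. Choose $b-b_0$ disjoint members of $\mathcal X$ inside $R'$. For each, replace the off family by the on family and its bridge, keeping the attaching tubes. By Lemma \ref{lem:absorber}, we obtain a system with $b-b_0$ more tubes. Lemma \ref{lem:glue} completes the proof.
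\end{proof}

Taking $a=0$ and using Proposition \ref{prop:known}, we obtain the following.

\begin{corollary}\label{cor:heawood}
Let $d\geq3$ and let $b$ be sufficiently large. The minimum number of vertices in a triangulation of $(S^{d-1}\times S^1)^{\#b}$ is the least $n\geq d+2$ with $\binom{n-d-1}2\geq\binom{d+2}2b$. This manifold has a tight triangulation if and only if equality holds for this $n$.
\end{corollary}

Equality occurs for infinitely many $b$, for example whenever $n\equiv d+1\pmod{2\kappa}$ and $b=\binom{n-d-1}2/\kappa$.

\section{Sphere bundles over the 2-sphere}

By the theorem of Datta and Murai, a counterexample needs homology in some degree $1<i<d-1$. In this section, we construct semi-tight manifolds with $\beta_2=1$. We describe them through their dual cell complexes, in the manner of the cellular resolutions of Bayer and Sturmfels \cite{BS}.

\begin{definition}
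A {\em labelled sphere of order $d$} is a regular cell decomposition $G$ of $S^2$, together with distinct finite sets $\lambda(c)$ of {\em letters} for its cells $c$, such that
\begin{enumerate}[{\rm(a)}]
\item $|\lambda(c)|=d+2-\dim c$, and $\lambda(c)\subseteq\lambda(c')$ whenever $c'$ is a face of $c$;
\item for every non-empty set $\sigma$ of letters, the subcomplex $G_\sigma=\{c:\sigma\subseteq\lambda(c)\}$ is empty or contractible.
\end{enumerate}
We call the $0$-cells {\em nodes}, and write $N(G)$ for the simplicial complex of all subsets of labels.
\end{definition}

\begin{lemma}\label{lem:labelled}
Let $G$ be a labelled sphere of order $d\geq4$. Then $N=N(G)$ is a combinatorial $(d+1)$-manifold with boundary, homotopy equivalent to $S^2$. Its boundary is simply connected and has the same graph. If this graph is chordal and each of its triangles is a face of $N$, then $\partial N$ is semi-tight.
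\end{lemma}

\begin{proof}
Let $\sigma\in N$. If $|\sigma|=d+1$, then $G_\sigma$ is connected and has at most one $1$-cell. So $\lk_N(\sigma)$ has two points if $\sigma$ is a label, and one point otherwise. If $|\sigma|=d$, the link is therefore a graph with degrees at most $2$. Its edges correspond to the nodes of $G_\sigma$, and its vertices of degree $2$ to the $1$-cells. Since $G_\sigma$ is contractible, the link is a cycle if $\sigma$ is a label, and a path otherwise. It also follows that $G_{\lambda(c)}$ is the closure of $c$. So inclusion of labels is exactly the reverse of the face order of $G$.

We show by descending induction that the link is a PL ball when $0<|\sigma|<d$. By induction, it is a combinatorial manifold whose interior faces are the sets $\lambda(c)\setminus\sigma$ with $c\in G_\sigma$. On removing a collar, a compact combinatorial manifold becomes a regular neighborhood of the order complex of its interior faces. Here that complex is the barycentric subdivision of $G_\sigma$. It is contractible and planar, hence collapsible, so the link is a ball \cite[Chapter 3]{RS}. The same argument for $\sigma=\emptyset$ shows that $N$ is a regular neighborhood of $G$, with the labels as its interior faces. In particular, $\partial N$ contains the $(d-2)$-skeleton of $N$.

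The complex $N[W]$ is the nerve of the subcomplexes $G_w$ with $w\in W$. So it is homotopy equivalent to their union in $S^2$, naturally in $W$. Hence $H_i(N[W])\to H_i(N)$ is injective for $i\geq2$. Under the last hypothesis, $N[W]$ has the $2$-skeleton of the clique complex of a chordal graph, so $H_1(N[W])=0$. Thus $\partial N$ has the required injectivity for $1\leq i\leq d-3$, and Lemma \ref{lem:morse}(ii) applies.
\end{proof}

Let $m\geq5$ be odd. Take great circles $\ell_1,\dots,\ell_m$ on $S^2$ such that no three of them and the equator have a common point. The letters are the closed hemispheres $p_i,q_i$ bounded by the $\ell_i$, and two further letters $u_1,u_2$. For a cell $c$ of the arrangement, let $S(c)$ be the set of these hemispheres which contain $c$, and $S^\circ(c)$ the set of those whose interiors contain $c$. The $2m$ points where the $\ell_i$ meet the equator are called {\em tips}. Color them alternately $u_1$ and $u_2$. Since $m$ is odd, antipodal tips have different colors. We define a labelled complex $G^m$ with three kinds of cells.
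\begin{enumerate}[{\rm(a)}]
\item Each crossing point, arc or region $c$ of the arrangement in the open northern hemisphere is a cell, with label $S(c)$.
\item Each crossing point, arc or region $c$ in the open southern hemisphere gives a dual cell $c^*$ of dimension $2-\dim c$, with label $S^\circ(c)\cup\{u_1,u_2\}$. These cells form a disc.
\item Each tip $t$, of color $u$, is a node with label $S(t)\cup\{u\}$. If $R,R'$ are the southern regions at $t$, then $t$ is joined to $R^*$ and $R'^*$ by $1$-cells with labels $S^\circ(R)\cup\{u\}$ and $S^\circ(R')\cup\{u\}$. The triangle $tR^*R'^*$ is a $2$-cell with label $S^\circ(t)\cup\{u\}$.
\end{enumerate}
The $1$-cells in (c) form a cycle which replaces the equator. Thus a northern region which reaches the equator between tips $t$ and $t'$ is closed off by a path $t,R^*,t'$.

\begin{lemma}\label{lem:odd}
$G^m$ is a labelled sphere of order $m$, and any three of its $2m+2$ letters lie in a common label.
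\end{lemma}

\begin{proof}
Cells of the arrangement in an open hemisphere are determined by their signs, and consecutive tips have different colors. So the labels are distinct. Their sizes and inclusions are as required. Let $\sigma=\sigma_0\cup U$ be non-empty, where $\sigma_0$ is a set of hemispheres and $U\subseteq\{u_1,u_2\}$. Let $K$ be the intersection of the hemispheres in $\sigma_0$.

Suppose $\{p_i,q_i\}\subseteq\sigma_0$. If $U=\emptyset$, then $G^m_\sigma$ is the part of $K$ on the closed northern half of $\ell_i$, which is a path or is empty. If $U\neq\emptyset$, then $G^m_\sigma$ consists of at most one tip.

Suppose that $\sigma_0$ contains no such pair. The cells of kind (b) in $G^m_\sigma$ are dual to the southern cells in the interior of $K$. By convexity, they form a complex which is contractible or empty. Each tip in $G^m_\sigma$ is attached to this complex by a triangle or by a single $1$-cell. So the cells of kinds (b) and (c) in $G^m_\sigma$ form a complex $L$ which is contractible or empty. If $U\neq\emptyset$, then $G^m_\sigma=L$. If $U=\emptyset$, then $G^m_\sigma$ is the union of $L$ and a copy of the convex northern part of $K$. When both are non-empty, they meet in a path, which corresponds to the arc of the equator in $K$. This proves condition (b) of the definition.

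Three hemispheres bounded by different circles contain a common region. Two such hemispheres contain a common southern region, and so does one hemisphere. Finally, the northern half of $\ell_i$ crosses every other circle and has a tip of each color. This covers all triples.
\end{proof}

To reach even orders, we shall cut $G^m$ along a cycle.

\begin{lemma}\label{lem:cycle}
For a suitable choice of the circles, the $1$-skeleton of $G^m$ contains a cycle $Z$ such that the complexes $Z_v=Z\cap G^m_v$ have the following properties.
\begin{enumerate}[{\rm(i)}]
\item For every letter $v$, $Z_v$ is a path, and any two of these paths meet.
\item If $Z_a\cap Z_e$ is disconnected, then one of its two components is a single node, and the two $1$-cells of $Z$ at this node lie on a common $2$-cell. This happens for exactly $m+1$ pairs $\{a,e\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the open northern hemisphere with the plane by central projection. Put $w_j=((-1)^{j+1},j)$ for $3\leq j\leq m$. Let $\ell_j$ be the line through $w_j$ and $w_{j+1}$ for $3\leq j<m$, and let $\ell_2$ be the horizontal axis. Let $\ell_1$ pass through $w_3$ with a very large positive slope, and $\ell_m$ through $w_m$ with a very large negative slope. Perturb the lines slightly into general position, keeping the names of the crossing points. Let $p_j$ be the side below $\ell_j$ and $q_j$ the side above it. The vertical axis crosses $\ell_1,\dots,\ell_m$ in this order. It passes through regions $R_0,\dots,R_m$ with $S(R_j)=\{q_1,\dots,q_j,p_{j+1},\dots,p_m\}$.

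The cycle $Z$ has nodes $n_0,\dots,n_{2m+1}$. Here $n_0$ is the tip at the lower end of $\ell_1$, $n_1=\ell_1\cap\ell_2$, $n_j=w_{j+1}$ for $2\leq j<m$, and $n_m$ is the tip at the upper end of $\ell_m$. Further, $n_{m+1+j}=(-R_j)^*$ for $0\leq j\leq m$, where $-R_j$ is the region antipodal to $R_j$. Consecutive nodes are adjacent in $G^m$. The tip $n_0$ is next to the antipode of $n_m$, so $n_0$ and $n_m$ have the same color, say $u_1$. The nodes whose labels do not contain a given letter have indices in the following intervals, taken modulo $2m+2$:
\[
\begin{array}{lll}
p_1:[3,m+1],&p_2:[2,m+2],&p_j:[j+1,m+j]\quad(j\geq3),\\[2pt]
u_1:[1,m-1],&u_2:[0,m],&q_j:[m+j+1,2m+j]\quad(j\geq1).
\end{array}
\]
No two of these intervals cover all indices, which gives (i). The complex $Z_a\cap Z_e$ is disconnected exactly when the two intervals are disjoint and are separated by a node on each side. These pairs are listed below, each with a node which forms a component:
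\[
\begin{array}{c|ccccc}
\{a,e\}&\{u_1,q_1\}&\{u_1,p_m\}&\{p_1,q_3\}&\{p_j,q_{j+1}\},\ 3\leq j<m&\{p_1,q_2\}\\ \hline
\text{node}&n_0&n_m&n_2&n_j&n_{m+2}
\end{array}
\]
The tips $n_0$ and $n_m$ have degree three. At $n_2,\dots,n_{m-1}$, the cycle turns from one line onto another. The two $1$-cells at $n_{m+2}$ are dual to the sides of $-R_1$ on $\ell_1$ and $\ell_2$, and these sides meet at a corner. In each case the two $1$-cells lie on a common $2$-cell.
\end{proof}

\begin{theorem}\label{thm:bundle}
For every $d\geq5$, there is a combinatorial $(d+1)$-manifold $N_d$ with boundary, homotopy equivalent to $S^2$, such that $\partial N_d$ is simply connected and semi-tight and $g_2(\partial N_d)\geq\binom{d+1}2$. If $d$ is odd, then $\partial N_d$ is tight and has $2d+2$ vertices.
\end{theorem}

\begin{proof}
For odd $d$, take $N_d=N(G^d)$ and apply Lemmas \ref{lem:labelled}, \ref{lem:odd} and \ref{lem:morse}(iii).

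Let $d=m+1$ be even. Let $G=G^m$ and $Z$ be as in Lemma \ref{lem:cycle}, and let $V$ be the set of letters. Cut $G$ along $Z$ into closed discs $G^+$ and $G^-$, and insert the cylinder $Z\times[0,1]$ between them. Add a new letter $v_+$ to all labels in $G^+$, and a new letter $v_-$ to all labels in $G^-$. Give $c\times[0,1]$ the old label of $c$. The resulting complex $G'$ has distinct labels and satisfies condition (a) for order $d$.

Let $\{a,e\}$ be a pair as in Lemma \ref{lem:cycle}(ii). Let $G^s$, where $s\in\{+,-\}$, be the disc containing the common $2$-cell. We {\em mark} the copy $F$ of the node in $G^s$, and put $\tau=\{a,e,v_s\}$. The node $F$ has degree three in $G'$, and its $1$-cells have the labels $\lambda(F)\setminus\{x\}$ with $x\in\tau$. So $F$ is an isolated point of $G'_\tau$. Truncate $F$, replacing it by a small triangle. With a new letter $z$, give the cells of this triangle the labels
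\[
(\lambda(F)\cup\{z\})\setminus X,\qquad\emptyset\neq X\subseteq\tau,
\]
the node with $X=\{x\}$ lying on the old $1$-cell with label $\lambda(F)\setminus\{x\}$. Doing this at all $d$ marked nodes, with different letters $z$, gives a complex $G''$ which satisfies (a).

We check (b). If $\sigma$ contains a letter $z$, then $G''_\sigma$ is a face of a triangle or is empty. Otherwise, the truncation at $F$ does not change the homotopy type of $G'_\sigma$ unless $\tau\subseteq\sigma\subseteq\lambda(F)$, in which case it deletes the isolated node $F$. If $\sigma\subseteq V$, then $G'_\sigma$ is homotopy equivalent to $G_\sigma$. If $v_+,v_-\in\sigma$, it is empty, and if $\sigma=\{v_s\}$, it is a disc. By symmetry, it remains to treat $\sigma=\sigma_0\cup\{v_+\}$ with $\sigma_0\subseteq V$ non-empty and $G_{\sigma_0}\neq\emptyset$. Here $G'_\sigma=G_{\sigma_0}\cap G^+$.

The complex $G_{\sigma_0}$ is contractible and meets $Z$ in disjoint paths. By the Mayer--Vietoris sequence, the components of $G_{\sigma_0}\cap G^+$ and $G_{\sigma_0}\cap G^-$ are acyclic, and so contractible since they are planar. They are the vertices of a tree whose edges are these paths. Suppose that two such paths $I_1,I_2$ lie in one component of $G_{\sigma_0}\cap G^-$. Each of the two arcs of $Z$ between $I_1$ and $I_2$ contains the complement of $Z_v$ for some $v\in\sigma_0$. So there are $a,e\in\sigma_0$ such that $I_1$ and $I_2$ lie in different components of $Z_a\cap Z_e$. These components are connected in $G_{\{a,e\}}\cap G^-$, so the marked node for $\{a,e\}$ lies in $G^+$. Thus one of $I_1,I_2$ leads to a leaf of the tree which the truncation deletes. A path in the tree between two surviving components in $G^+$ would contain two consecutive edges $I_1,I_2$ leading to no such leaf. Hence at most one component survives, and (b) holds.

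Let $N_d=N(G'')$. Its graph is complete on $V\cup\{v_+,v_-\}$, apart from the non-edge $v_+v_-$. The neighbors of a letter $z$ form the clique $\lambda(F)$. So the graph is chordal. Triples in $V$ are faces by Lemma \ref{lem:odd}. A triple $\{a,e,v_s\}$ is a face because $Z_a\cap Z_e$ is non-empty, and has a second component whenever a node is deleted. A triangle containing $z$ misses some $x\in\tau$, so it lies in $(\lambda(F)\cup\{z\})\setminus\{x\}$. By Lemma \ref{lem:labelled}, $\partial N_d$ is semi-tight. Each of the $d$ letters $z$ has degree $d+2$, so $g_2(\partial N_d)=\binom{d+1}2-1+d$.
\end{proof}

\begin{remark}
By Proposition \ref{prop:wall} below, $\partial N_d$ is an $S^{d-2}$-bundle over $S^2$. For odd $d$, it attains the lower bound of $2d+2$ vertices of Brehm and K\"uhnel \cite{BK}. The southern part of $G^m$ is modelled on the sign vector construction of Klee and Novik \cite{KN}, which triangulates $S^2\times S^{d-2}$ with $2d+4$ vertices.
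\end{remark}

\section{Tight triangulations and minimality}

In this section, we show that connected sums of semi-tight manifolds can be triangulated with smaller $g_2$, and we deduce the main theorem. We use the $9$-vertex triangulation $\CP^2_9$ of the complex projective plane \cite{KB}, and the $16$-vertex combinatorial manifold $K_{16}$ of Casella and K\"uhnel \cite{CK}, which is homeomorphic to the K3 surface. In both, any three vertices form a face. So both are semi-tight by Lemma \ref{lem:morse}(ii), and $g_2(\CP^2_9)=6$ and $g_2(K_{16})=55$.

Since $\pi_2(BPL)=\ZZ/2\ZZ$ is detected by $w_2$, the classification of stable thickenings \cite{Wa2} has the following special case.

\begin{proposition}[Wall]\label{prop:wall}
Let $N$ and $N'$ be compact PL manifolds of the same dimension at least $6$, with simply connected boundaries, each homotopy equivalent to a wedge of $2$-spheres. If some isomorphism $H_2(N;\ZZ)\to H_2(N';\ZZ)$ preserves $w_2$, then $N\cong N'$.
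\end{proposition}

\begin{lemma}\label{lem:cheap}
For every $d\geq5$, there are $q\geq1$ and a compact PL $(d+1)$-manifold $N'$ with $w_2=0$, homotopy equivalent to a wedge of $q$ two-spheres, whose boundary is simply connected and has a combinatorial triangulation with $g_2<q\binom{d+1}2$.
\end{lemma}

\begin{proof}
Products of simplices will carry their staircase triangulations, defined by fixed vertex orders. These have no new vertices and have one diagonal in each square.

Let $d\geq6$ and $e=d-4$. Take a cycle, a stacked $2$-sphere and a stacked $e$-sphere, each with $r$ vertices. Subdivide all their facets to get spheres $\Sigma_1,\Sigma_2,\Sigma_3$, with sets $A_1,A_2,A_3$ of new vertices. In the $(d+1)$-sphere $\Sigma=\Sigma_1*\Sigma_2*\Sigma_3$, the set $A=A_1\cup A_2\cup A_3$ induces a wedge of $q=\prod(|A_i|-1)$ two-spheres. Let $N'$ be its regular neighborhood, consisting of the points whose barycentric coordinates in $A$ sum to at least $1/2$. Then $w_2=0$, and $\partial N'$ is simply connected by general position. The cells of $\partial N'$ are the products $\alpha\times\beta$, where $\alpha\cup\beta\in\Sigma$, $\alpha\subseteq A$ and $\beta\cap A=\emptyset$. Its triangulation has one edge for each face with $(|\alpha|,|\beta|)=(2,1)$, $(1,2)$ or $(2,2)$.

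Divide the numbers of old vertices, of edges between old vertices, and of edges between old and new vertices of $\Sigma_i$ by $|A_i|$. As $r\to\infty$, the quotients tend to
\[
(\nu_i,\varphi_i,\delta_i)=(1,0,2),\quad(\tfrac12,\tfrac32,3),\quad(\tfrac1e,1+\tfrac1e,e+1)
\]
for $i=1,2,3$. Only $O(r^2)$ faces of $\Sigma$ miss one of the factors, while $q$ has order $r^3$. Hence $f_1(\partial N')/q$ tends to
\[
\sum_i\nu_i+\sum_{i<j}\nu_i\nu_j+\sum_i\varphi_i+\sum_{i\neq j}\delta_i\nu_j\leq2+\frac54+3+\Big(\frac{3d}2+2\Big)<\binom{d+1}2.
\]
Since $g_2\leq f_1+\kappa$, a large $r$ suffices.

Now let $d=5$. Let $D$ be a triangle in the plane with the origin in its interior. Let $Y$ be a combinatorial manifold whose boundary is a non-empty induced subcomplex. Write its faces as $\rho\cup\tau$, where $\rho$ consists of boundary vertices and $\tau$ of interior ones. Let $\widehat Y$ be the union of the joins $\rho*(\tau\times D)$. Then
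\[
|\widehat Y|=\{(x,y):x\in|Y|,\ y\in t(x)D\},
\]
where $t(x)$ is the sum of the coordinates of $x$ at interior vertices. The PL type of this set is the same for all non-negative PL functions $t$ which vanish exactly on $\partial Y$. Indeed, over a triangulation on which two such functions are linear, the two sets are isomorphic polytopal complexes. Taking $t$ to be the coordinate of a collar, extended by $1$, we see that $\widehat Y\cong Y\times D$. The boundary $\partial\widehat Y$ is obtained by using $\partial D$ in place of $D$, and it has the same graph as $\widehat Y$.

Let $Y$ be $K_{16}$ with one facet $\sigma$ deleted. Then $N'=Y\times D$ has the required topology, with $q=22$. The complex $\partial\widehat Y$ has $5+33=38$ vertices and $10+5\cdot33+33+6\cdot55=538$ edges, so its $g_2$ is $331$. Take $v\in\sigma$ and $L=\lk_Y(v)$. Then $L$ is a $3$-ball with induced boundary, and the link of $v$ in $\partial\widehat Y$ is $\partial\widehat L$. Replace the star of $v$ by the $5$-ball $\widehat L$. The interior faces of $\widehat L$ project onto $D$, so they do not occur in $\partial\widehat Y$, and we get another triangulation of $\partial N'$. It has lost one vertex and $37$ edges. So its $g_2$ is $300<22\cdot15$.
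\end{proof}

\begin{lemma}\label{lem:pair}
For every $d\geq4$, there are $d$-manifolds $Q\cong Q'$ such that $Q$ is semi-tight, $\beta_i(Q)=0$ for $2<i<d-2$, and $g_2(Q')<g_2(Q)$. For $d=4$, we can take $Q'$ semi-tight with $g_2(Q)-g_2(Q')=77$.
\end{lemma}

\begin{proof}
Let $d\geq5$, and take $N_d$, $N'$ and $q$ from Theorem \ref{thm:bundle} and Lemma \ref{lem:cheap}. Compare the boundary connected sum of $q+1$ copies of $N_d$ with that of $N_d$ and $N'$. On $H_2=\ZZ^{q+1}$, their classes $w_2$ are $(\xi,\dots,\xi)$ and $(\xi,0,\dots,0)$ for some $\xi\in\ZZ/2\ZZ$. These differ by a change of basis. By Proposition \ref{prop:wall}, the boundaries
\[
Q=(\partial N_d)^{\#(q+1)}\quad\text{and}\quad Q'=\partial N_d\#\partial N'
\]
are PL homeomorphic. We have $g_2(Q)-g_2(Q')\geq q\binom{d+1}2-g_2(\partial N')>0$, and $Q$ is semi-tight by Lemma \ref{lem:morse}(iv). Its Betti numbers are as stated, since $\partial N_d$ is a sphere bundle over $S^2$.

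Let $d=4$, where PL manifolds have unique smoothings. The intersection form of $K_{16}\#\CP^2\#\overline{\CP^2}$ is odd and indefinite of rank $24$. So it is the form of a connected sum of $24$ copies of $\CP^2$ with suitable orientations. By Wall's theorem \cite{Wa1}, these two simply connected manifolds become diffeomorphic after taking the connected sum with $j$ copies of $S^2\times S^2$, for some $j$. In the presence of a summand $\CP^2$, each $S^2\times S^2$ can be replaced by $\CP^2\#\overline{\CP^2}$. Thus a connected sum $Q$ of $24+2j$ copies of $\CP^2_9$ is PL homeomorphic to a connected sum $Q'$ of $K_{16}$ and $2+2j$ such copies. The difference of their numbers $g_2$ is $22\cdot6-55=77$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $d\geq4$, there is $\eta>0$ with the following property. For all large $n\equiv d+1\pmod{(d+1)(d+2)}$, there is a closed orientable combinatorial $d$-manifold with $n$ vertices which is tight over every field and is PL homeomorphic to a combinatorial manifold with at most $(1-\eta)n$ vertices. Its Betti numbers $\beta_i$ vanish for $2<i<d-2$.
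\end{theorem}

\begin{proof}
Take $Q,Q'$ from Lemma \ref{lem:pair}, oriented so that the homeomorphism preserves orientation. Let $c$ be given by Theorem \ref{thm:exist} for $\mathcal P=\{Q,Q'\}$. Put $a=\kappa\lfloor c'n^2\rfloor$, where the constant $c'>0$ is so small that $a\leq cn^2/4$ and $a\max(|g_2(Q)|,|g_2(Q')|)\leq n^2/16$. Since $\kappa$ divides $\binom{n-d-1}2$, there is an integer $b$ with
\[
a\,g_2(Q)+\kappa b=\binom{n-d-1}2.
\]
Theorem \ref{thm:exist} gives a semi-tight $n$-vertex triangulation of $Q^{\#a}\#M_b$. It is neighborly by \eqref{eq:g2}, and so tight by Lemma \ref{lem:morse}(iii).

Let $g=a\,g_2(Q')+\kappa b$. Then $a\leq\binom{n-d-1}2-g\leq n^2/8$. Let $n'\geq d+2$ be the least integer with $\binom{n'-d-1}2\geq g$. Since $a$ is at least a constant multiple of $n^2$, we have $n/2\leq n'\leq(1-\eta)n$ for a constant $\eta>0$. Moreover, $a\leq cn'^2$ and $\binom{n'-d-1}2-g\leq n'$. So Theorem \ref{thm:exist} also gives an $n'$-vertex triangulation of $(Q')^{\#a}\#M_b\cong Q^{\#a}\#M_b$.
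\end{proof}

Together with \cite{BDS}, this shows that the conjecture of K\"uhnel and Lutz holds in dimension $d$ if and only if $d\leq3$. In dimension $4$, the smaller triangulation can be tight as well.

\begin{corollary}\label{cor:four}
For every $r$, there is a closed PL $4$-manifold which has tight triangulations with $r$ different numbers of vertices.
\end{corollary}

\begin{proof}
Take $n$, $a$ and $b$ as in the last proof, with $d=4$. For $0\leq i<r$, put $n_i=n-77i$ and $a_i=i(n+n_i-11)/2$. Then $a_i$ is an integer, $a_i\leq a$ for large $n$, and $\binom{n-5}2-\binom{n_i-5}2=77a_i$. Apply Theorem \ref{thm:exist} with $n_i$ vertices, $a_i$ copies of $Q'$ and $a-a_i$ copies of $Q$. The result is a neighborly semi-tight triangulation of $Q^{\#a}\#M_b$, which is tight by Lemma \ref{lem:morse}(iii).
\end{proof}

\begin{remark}
The proofs give no useful bound on the size of the smallest counterexample. All our counterexamples have a large first Betti number, and we do not know whether simply connected tight manifolds are always vertex minimal.
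\end{remark}

\end{document}
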